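\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{deff}{Definition}[section]
\newtheorem{teo}[deff]{Theorem}
\newtheorem{lema}[deff]{Lemma}
\newtheorem{cor}[deff]{Corollary}
\newtheorem{prop}[deff]{Proposition}
\newtheorem{fact}[deff]{Fact}
\newtheorem{ejem}[deff]{Example}
\theoremstyle{definition}
\newtheorem{obs}[deff]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\begin{center}
\textbf{THE ALGEBRAIC DEGREE OF NON-CONVEX PATCHWORKS}

\medskip
{\footnotesize December 2026. \textit{Mathematics Subject Classification}: 14P25, 52B20, 57K45.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\footnotesize
ABSTRACT. In \cite{IS} Viro's patchworking was studied for non-convex subdivisions, and it was asked how far the resulting hypersurfaces are from algebraic ones. We measure this by the least degree of a real algebraic hypersurface of the same topological type. For every $n\geq 3$ we prove that the maximum of this number over the T-hypersurfaces of degree $d$ in $\RP^n$ lies between $c\,d^{n/2}$ and $C\,d^n\log^2 d$. Thus the price of dropping convexity is a power of the degree, with an exponent that grows linearly with the dimension. For $n=3$ the examples can be taken primitive.
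\end{quote}

\section{Introduction}

I. Itenberg and E. Shustin present their paper \cite{IS} as a first step in the study of two questions: ``how far are combinatorial hypersurfaces from the algebraic ones, and how crucial is the convexity condition in the Viro theorem?'' The basic combinatorial hypersurfaces are the T-hypersurfaces. A T-hypersurface of degree $d$ in $\RP^n$ is built from a lattice triangulation of the simplex of size $d$ and a choice of signs at its vertices. If the triangulation is convex, the theorem of O. Viro \cite{V} says that the result is isotopic to a real algebraic hypersurface of degree $d$.

Most of what has been published on the non-convex case points to a close resemblance with algebraic hypersurfaces. J. A. De Loera and F. J. Wicklin \cite{DW} obtained consequences of B\'ezout's theorem for arbitrary T-curves. The generalized Harnack inequality and the classical congruences are proved without convexity in \cite{IS}. More recently, E. Brugall\'e, L. L\'opez de Medrano and J. Rau \cite{BLR} extended the Renaudineau--Shaw bounds on Betti numbers to all primitive triangulations. In the other direction, B. Bertrand and E. Brugall\'e \cite{BB} patchworked pseudoholomorphic curves in ruled surfaces whose position with respect to the ruling is not algebraic. None of these works decides whether the two classes of hypersurfaces agree up to a constant factor in the degree.

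We show that for $n\geq 3$ they do not. There are T-hypersurfaces of degree $d$ in $\RP^n$ all of whose algebraic models, singular or not, have degree at least $c\,d^{n/2}$. In particular, the isotopy form of Question 2 in the introduction of \cite{IS} has a negative answer for these $n$, even if the algebraic hypersurface is allowed to have degree $o(d^{n/2})$. Conversely, every T-hypersurface of degree $d$ is isotopic to a nonsingular algebraic hypersurface of degree at most $C\,d^n\log^2d$. The exact exponent, which lies between $n/2$ and $n$, is not determined here, and the lower bound says nothing about plane curves.

The lower bound comes from looking at the lattice in irrational directions. In suitable coordinates every axis-parallel box of large enough volume contains a lattice point, however thin the box is. This allows us to stack about $d^n$ parallel copies of each component of a fixed link inside a lattice triangulation of size $d$. An algebraic hypersurface of degree $D$ can separate only about $D^2$ such copies. The ingredients are classical. The lattices are those used in numerical integration by K. K. Frolov \cite{F} (see also \cite{Sk}). The sizes of the boxes vary slowly in the sense of \cite[\S 1.4]{Ho}. The link is detected by a higher linking number of the kind studied in \cite{K}. The upper bound rests on the rational approximation of D. J. Newman \cite{N}.

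In Section \ref{sprel} we recall the construction of T-hypersurfaces and collect the known facts that we need. In Section \ref{slat} we realize triangulations with very thin simplices as lattice triangulations. Section \ref{slinks} contains the links and the restriction they impose on polynomials. The main result, Theorem \ref{main}, is proved in Section \ref{sdeg}. Three standard facts are proved in an appendix, in the form in which we use them.

\section{Preliminaries on T-hypersurfaces}\label{sprel}

We fix an integer $n\geq 3$. The letters $c$ and $C$ denote positive constants which depend only on $n$ and may change from line to line. A \emph{box} is a product of intervals, so its sides are parallel to the axes. Let $\Delta\subset\R^n$ be the simplex with vertices $0,e_1,\dots,e_n$.

A \textbf{lattice triangulation} of $d\Delta$ is a rectilinear triangulation with vertices in $\Z^n$. It is \textbf{primitive} if all its $n$-simplices have volume $1/n!$. It is \textbf{convex} if its $n$-simplices are the domains of linearity of a convex function.

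Let $\tau$ be a lattice triangulation of $d\Delta$, and let $s$ assign a sign $\pm1$ to each vertex. Adding the coordinate $x_0=d-x_1-\dots-x_n$, we regard $d\Delta$ as a facet of the cross-polytope $\{\|x\|_1\leq d\}\subset\R^{n+1}$. The reflections in the coordinate hyperplanes extend $\tau$ to a triangulation $\widetilde\tau$ of the boundary of the cross-polytope. We extend the signs by
$$s(\epsilon_0v_0,\dots,\epsilon_nv_n)=\epsilon_0^{v_0}\cdots\epsilon_n^{v_n}\,s(v_0,\dots,v_n),\qquad \epsilon_a=\pm1,$$
so that $s(-v)=(-1)^ds(v)$. Each $x\in\R^{n+1}$ has a unique expression $x=\sum_v\lambda_v(x)v$ in which $\lambda_v(x)\geq0$ and the vertices with $\lambda_v(x)>0$ span a simplex of $\widetilde\tau$. Put
$$f=\sum_v s(v)\lambda_v,\qquad \widetilde H=\{x\in S^n:f(x)=0\}.$$

\begin{deff}
The image $H$ of $\widetilde H$ in $\RP^n$ is the \textbf{T-hypersurface of degree $d$} defined by $(\tau,s)$. It is called primitive if $\tau$ is primitive.
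\end{deff}

This is the usual construction, since the zero set of $f$ in a simplex is the convex hull of the midpoints of the edges whose ends have opposite signs.

\begin{fact}[Viro's theorem, \cite{V}]\label{viro}
If $\tau$ is convex, then there is a nonsingular real algebraic hypersurface $Z$ of degree $d$ such that $(\RP^n,Z)$ is homeomorphic to $(\RP^n,H)$.
\end{fact}

\begin{deff}
The \textbf{algebraic degree} $\ad(H)$ is the least degree of a non-constant real homogeneous polynomial whose zero set $Z$ is such that $(\RP^n,Z)$ is homeomorphic to $(\RP^n,H)$. We denote by $D_n(d)$ the supremum of $\ad(H)$ over all T-hypersurfaces of degree $d$ in $\RP^n$.
\end{deff}

Note that we allow singular $Z$ and arbitrary homeomorphisms. This makes the lower bound stronger. The upper bound will be proved with nonsingular $Z$ and ambient isotopies.

\begin{fact}[{\cite[Thm.~2]{W}}]\label{warren}
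If $q$ is a real polynomial of degree at most $e$ in $m$ variables, with $e\geq1$, then $\{q\neq0\}\subset\R^m$ has at most $6(2e)^m$ connected components.
\end{fact}

The next result is only needed to make our examples primitive when $n=3$.

\begin{fact}[\cite{KS}, \cite{SZ}]\label{four}
Let $T\subset\R^3$ be a lattice tetrahedron with no lattice points other than its vertices. Then $4T$ has a primitive triangulation which induces on each facet the standard subdivision into $16$ congruent triangles.
\end{fact}

\begin{obs}\label{obsfour}
For any lattice triangulation $\tau$ in dimension three, $4\tau$ has a primitive refinement. Indeed, stellar subdivisions at the unused lattice points refine $\tau$ into tetrahedra as in Fact \ref{four}, and the triangulations of their dilates agree on common faces.
\end{obs}

\section{Lattice triangulations with thin simplices}\label{slat}

Throughout this section $Q=[-1,1]^n$. We shall prescribe the shape of the simplices near each point of $Q$ by means of a box of constant volume.

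\begin{deff}\label{gauge}
Let $\varepsilon\in\{1,\frac12,\frac14,\dots\}$. A \textbf{gauge of size $\varepsilon$} is a map $h=(h_1,\dots,h_n):Q\to\{1,\frac12,\frac14,\dots\}^n$ such that\\
\emph{(a)} $h_1(x)\cdots h_n(x)=\varepsilon^n$ for all $x\in Q$,\\
\emph{(b)} if $x,y\in Q$ and $|x_a-y_a|\leq h_a(x)$ for all $a$, then $2^{-n}\leq h_a(y)/h_a(x)\leq 2^n$ for all $a$, and\\
\emph{(c)} $h=(\varepsilon,\dots,\varepsilon)$ on $\partial Q$.
\end{deff}

By (a), a gauge takes only finitely many values. Put $L=2^{5n+1}$.

\begin{lema}\label{adapted}
For every gauge $h$ there is a triangulation $K$ of $Q$ with the following property. If $\sigma\in K$, $x\in\sigma$ and $v,v'$ are vertices of $\sigma$, then $L(v_a-v'_a)/h_a(x)$ is an integer of absolute value at most $L$, for all $a$. In particular,
\begin{equation}\label{small}
|y_a-x_a|\leq h_a(x)\quad\text{for all }x,y\in\sigma\text{ and all }a.
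\end{equation}
\end{lema}

\begin{proof}
We first cut $Q$ into boxes. For each $x\in Q$ choose a product of closed dyadic intervals, of lengths $h_1(x),\dots,h_n(x)$, which contains $x$ and lies in $Q$. Only finitely many boxes $B_1,\dots,B_p$ arise. By (b), if $z\in B_k$ then the $a$-th side of $B_k$ is within a factor $2^n$ of $h_a(z)$. Hence, if two of the boxes meet, their corresponding sides are within a factor $4^n$ of each other.

Divide every side of $B_k$ into $4^n$ equal parts. Since the intervals are dyadic, each resulting small box is, for every $l$, either contained in $B_l$ or disjoint from the interior of $B_l$. Call it a \emph{tile} if it is not contained in any $B_l$ with $l<k$. The tiles cover $Q$ and have disjoint interiors. The $a$-th side of a tile containing $z$ is a dyadic interval of length between $2^{-3n}h_a(z)$ and $h_a(z)$.

The tiles need not meet face to face. For $x\in Q$, let $C(x)$ be the intersection, over all tiles $T$ containing $x$, of the relatively open face of $T$ which contains $x$. It is a relatively open box. Let $y\in C(x)$. Every tile containing $x$ has the same tangent cone at $y$ as at $x$, and so does $Q$. Therefore these tiles cover a neighbourhood of $y$ in $Q$, and no other tile contains $y$. It follows that $C(y)=C(x)$, so the sets $C(x)$ form a finite partition of $Q$ into cells.

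If $y$ lies in the closure of $C(x)$, then so does $C(y)$, since this closure is the intersection of the corresponding closed faces. Thus the relative boundary of a cell is a union of cells. We define $K$ by induction on the dimension of the cells, coning the boundary of each cell from its centre.

Let $\sigma\in K$ and $x\in\sigma$. The simplex $\sigma$ lies in a tile, which gives \eqref{small}. A vertex $v$ of $\sigma$ is the centre of $C(v)$, so $v_a$ is an integer multiple of $2^{-3n-1}h_a(v)$. Since $h_a(v)\geq4^{-n}h_a(x)$ and both numbers are powers of $2$, $v_a$ is an integer multiple of $h_a(x)/L$.
\end{proof}

We now move the vertices of $K$ to a lattice. The following two facts are well known, and are proved in Appendix \ref{applat}.

\begin{fact}[see \cite{F}, \cite{Sk}]\label{frolov}
There are a lattice $\Lambda\subset\R^n$ and a number $V$ such that every closed box of volume at least $V$ meets $\Lambda$.
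\end{fact}

\begin{fact}\label{orient}
Let $\Sigma\subset\R^n$ be a triangulated $n$-simplex. Let $g:\Sigma\to\R^n$ be the identity on $\partial\Sigma$, and affine with positive determinant on each $n$-simplex of the triangulation. Then $g$ is a homeomorphism of $\Sigma$ onto itself.
\end{fact}

\begin{teo}\label{realize}
There are a simplex $\Sigma$, containing $Q$ in its interior, and a constant $C_0$, both depending only on $n$, with the following property. Let $h$ be a gauge of size $\varepsilon$ and let $K$ be as in Lemma \ref{adapted}. Then $K$ extends to a triangulation $K^+$ of $\Sigma$ such that, for every integer $d\geq C_0/\varepsilon$, some homeomorphism $\Sigma\to d\Delta$ which is affine on each simplex carries $K^+$ onto a lattice triangulation.
\end{teo}

\begin{proof}
Choose an affine automorphism $\alpha$ of $\R^n$ whose linear part maps $\Z^n$ onto a positive multiple of $\Lambda$, and such that $\Sigma=\alpha(\Delta)$ contains $Q$ in its interior. Put $\Lambda_d=\alpha(\frac1d\Z^n)$. This set contains the vertices of $\Sigma$. By Fact \ref{frolov} it meets every closed box of volume at least $V'/d^n$, where $V'$ depends only on $n$.

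Starting from the single cell $Q$, add the vertices of $\Sigma$ one at a time, joining each of them to the boundary cells which are visible from it. We obtain a polytopal subdivision of $\Sigma$, independent of $h$. Its $n$-cells other than $Q$ are joins $F*G$, where $F$ is a proper face of $Q$, $G$ is a face of $\Sigma$ and $\dim F+\dim G=n-1$. Let $K^+$ consist of the simplices of $K$, the joins $\sigma*G$ with $\sigma\in K$ and $\sigma\subset F$, and their faces. The simplices of $K^+$ which lie in $\partial\Sigma$ are faces of $\Sigma$.

Let $\kappa>0$ be a constant to be chosen, and put $C_0=(V')^{1/n}/\kappa$. Let $d\geq C_0/\varepsilon$. By (a), for each vertex $v$ of $K$ we can choose $g(v)\in\Lambda_d$ with
$$|g(v)_a-v_a|\leq\kappa h_a(v)\quad\text{for all }a.$$
Let $g$ fix the vertices of $\Sigma$, and extend it affinely over the simplices of $K^+$. We claim that if $\kappa$ is small, in terms of $n$ only, then $g$ preserves the orientation of every $n$-simplex.

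\textit{Simplices of $K$.} Let $v_0,\dots,v_n$ be the vertices. The matrix with entries $L(v_j-v_0)_a/h_a(v_0)$ is a nonsingular integer matrix with entries bounded by $L$. By \eqref{small} and (b), replacing each $v_j$ by $g(v_j)$ in the numerators changes the entries by at most $(2^n+1)L\kappa$. For small $\kappa$ this does not change the sign of the determinant.

\textit{Simplices $\sigma*G$.} Let $v_0,\dots,v_p$ be the vertices of $\sigma$, where $p=\dim F$, and let $z_{p+1},\dots,z_n$ be those of $G$. Consider the matrix with columns $L(v_j-v_0)/\varepsilon$ and $z_j-v_0$. By (c), its entries are bounded and its first $p$ columns are integer vectors spanning the coordinate subspace parallel to $F$. Its determinant is therefore a nonzero integer times the determinant of the vectors $z_j-v_0$ modulo that subspace. The latter is a nonzero number which depends only on $F$ and $G$. The entries change by at most $2L\kappa$ when we apply $g$, so again the sign is preserved for small $\kappa$.

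By Fact \ref{orient}, $g$ is a homeomorphism of $\Sigma$. The required map is $x\mapsto d\,\alpha^{-1}(g(x))$.
\end{proof}

\section{Examples of links with a common transversal}\label{slinks}

We write the points of $\R^{r+1}$ as $(y,t)$, with $y\in\R^r$ and $t\in\R$. A line is \emph{vertical} if it is parallel to the axis $\ell=\{y=0\}$.

\begin{ejem}\label{link}
For every $r\geq1$ there are pairwise disjoint, compact, connected smooth submanifolds $A_1,\dots,A_r\subset\R^{r+1}$, of dimension $r-1$ and without boundary, such that\\
\emph{(i)} $A_i$ lies in the hyperplane $\{y_i=0\}$,\\
\emph{(ii)} the tangent space of $A_i$ at each point of $A_i\cap\ell$ is $\{y_i=t=0\}$, and\\
\emph{(iii)} there is exactly one choice of points $a_i\in A_i\cap\ell$ with $t(a_1)>\dots>t(a_r)$.
\end{ejem}

For $r=1$ take a point of $\ell$. To pass from $r$ to $r+1$ we spin the link and add a sphere. After a translation along $\ell$, we may assume that $A_1,\dots,A_r$ lie in the interior of a closed round ball $B\subset\{t>0\}$ centred on $\ell$. In $\R^{r+2}$ put
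\begin{align*}
A_i'&=\Big\{(y,y_{r+1},t):\big(y,\sqrt{y_{r+1}^2+t^2}\,\big)\in A_i\Big\}\qquad(1\leq i\leq r),\\
A_{r+1}'&=\{(y,0,t):(y,t)\in\partial B\}.
\end{align*}
These manifolds are connected and pairwise disjoint, and they satisfy (i) and (ii).

The sphere $A'_{r+1}$ meets the axis at two heights $0<t_-<t_+$. The other manifolds meet it at the old heights, which lie between $t_-$ and $t_+$, and at their negatives. So a decreasing choice of points must end at $t_-$, and its other terms must be the old decreasing choice. This proves (iii). For $r=2$ we obtain the Hopf link.

\medskip
From now on $r=n-1$, so that the link lies in $\R^n$ and $A_i\subset\{x_i=0\}$. We rescale it and fix $\rho>0$ so that the closed $4\rho$-neighbourhoods of the $A_i$, for the maximum norm, are pairwise disjoint and lie in the interior of $Q$. Let $U$ be the interior of the simplex $\Sigma$ of Theorem \ref{realize}.

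\begin{prop}\label{transversal}
Let $\psi:U\to\R^n$ be continuous and injective, and let $b_1,\dots,b_r\in[0,\rho]$. Then some vertical line meets all the sets $\psi(A_i+b_ie_i)$.
\end{prop}

\begin{proof}
Put $\gamma(a,a')=(a-a')/|a-a'|$ and consider
$$\Gamma:A_1\times\dots\times A_r\to(S^{n-1})^{r-1},\qquad \Gamma(a_1,\dots,a_r)=\big(\gamma(a_i,a_{i+1})\big)_{1\leq i<r}.$$
Both manifolds have dimension $r(r-1)$. A preimage of $(e_n,\dots,e_n)$ consists of points of decreasing heights on a vertical line. By (i) this line is $\ell$, so by (iii) the preimage is unique.

By (ii), a tangent vector at this preimage is a tuple of vectors $\eta_i\in\R^r$ such that the $i$-th coordinate of $\eta_i$ vanishes. It lies in the kernel of $d\Gamma$ only if $\eta_1=\dots=\eta_r$, and then it is zero. Hence $\Gamma$ has degree $1$ modulo $2$. By homotopy, the same is true when each $A_i$ is replaced by $A_i+b_ie_i$.

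Let $U^{(2)}$ be the space of pairs of distinct points of $U$. As $U$ is open and convex, $\gamma:U^{(2)}\to S^{n-1}$ is a homotopy equivalence. On a small sphere $\{(x,x_0):|x-x_0|=\text{const}\}$ the map $\gamma\circ(\psi\times\psi)$ has degree $\pm1$, this being the local degree of the embedding $\psi$. So $\gamma$ and $\gamma\circ(\psi\times\psi)$ pull back the generator of $H^{n-1}(S^{n-1};\Z/2)$ to the same class.

Taking cup products, we see that the map
$$(a_1,\dots,a_r)\mapsto\big(\gamma(\psi(a_i),\psi(a_{i+1}))\big)_{1\leq i<r}$$
on $\prod_i(A_i+b_ie_i)$ also has degree $1$ modulo $2$. In particular it takes the value $(e_n,\dots,e_n)$.
\end{proof}

\begin{cor}\label{count}
Let $\psi:U\to\R^n$ be continuous and injective, and let $J\subset[0,\rho]$ have $M$ elements. Let $p$ be a polynomial of degree at most $e$, with $e\geq1$. Suppose that the $rM$ sets $\psi(A_i+be_i)$, for $1\leq i\leq r$ and $b\in J$, lie in pairwise distinct connected components of $\{p\neq0\}$. Then $M\leq Ce^2$.
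\end{cor}

\begin{proof}
Consider
$$\Omega=\{(y,t_1,\dots,t_r)\in\R^r\times\R^r:p(y,t_1)\cdots p(y,t_r)\neq0\}.$$
To a point of $\Omega$ assign the $r$-tuple of components of $\{p\neq0\}$ which contain $(y,t_1),\dots,(y,t_r)$. This assignment is locally constant. Applying Proposition \ref{transversal} to each element of $J^r$, we see that it takes at least $M^r$ values. By Fact \ref{warren}, $M^r\leq6(2re)^{2r}$.
\end{proof}

\section{The algebraic degree of T-hypersurfaces}\label{sdeg}

We can now state the main result. Its two halves are proved in Subsections \ref{slower} and \ref{supper}.

\begin{teo}\label{main}
For every $n\geq3$ there are constants $c,C>0$ such that
$$c\,d^{n/2}\leq D_n(d)\leq C\,d^n\log^2d\qquad\text{for all }d\geq2.$$
\end{teo}

\subsection{The lower bound}\label{slower}

We prove a statement which is stable under refinement. The lower bound in Theorem \ref{main} is its case $m=1$, the finitely many small values of $d$ being absorbed in the constant.

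\begin{teo}\label{lower}
For every sufficiently large $d$ there is a lattice triangulation $\tau_d$ of $d\Delta$ with the following property. For every integer $m\geq1$, every lattice triangulation of $md\Delta$ which refines $m\tau_d$ carries signs whose T-hypersurface $H$ satisfies $\ad(H)\geq c\,d^{n/2}$.
\end{teo}

The proof requires a gauge whose boxes near $A_i$ are wide, very thin plates parallel to $\{x_i=0\}$. Let $\beta_i(x)$ be the distance from $x-x_ie_i$ to $A_i$, for the maximum norm. Let $\varepsilon\leq\rho/8$ be a power of $2$, and put
$$w_k=2^k\varepsilon,\qquad u_k=2^{-(n-1)k}\varepsilon\qquad(k\geq0).$$
Let $k_0\geq1$ be the largest integer with $w_{k_0}\leq\rho/4$. For $1\leq i\leq r$ and $1\leq k\leq k_0$ define
$$W_{i,k}=\{x\in Q:\ \beta_i(x)\leq2\rho-2w_k,\ \ |x_i|\leq2\rho+2u_{k-1}\}.$$
These sets decrease with $k$ and lie in the $3\rho$-neighbourhood of $A_i$.

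The \emph{level} of $x$ is the largest $k$ such that $x\in W_{i,k}$ for some $i$, which is then unique. In that case we set $h_i(x)=u_k$, and $h_a(x)=w_k$ for $a\neq i$. If $x$ lies in no $W_{i,k}$, its level is $0$ and we set $h(x)=(\varepsilon,\dots,\varepsilon)$.

\begin{lema}\label{isgauge}
The map $h$ is a gauge of size $\varepsilon$.
\end{lema}

\begin{proof}
Conditions (a) and (c) are clear. For (b), let $x$ have level $k$ and let $|x_a-y_a|\leq h_a(x)$ for all $a$. If $k\geq1$, let $i$ be the index attached to $x$. Then $y$ lies in the $4\rho$-neighbourhood of $A_i$, so no other index can be attached to $y$. If $k=0$, let $i$ be arbitrary. It suffices to show that the level of $y$ differs from $k$ by at most one.

If $k\geq2$, then
$$\beta_i(y)\leq2\rho-w_k=2\rho-2w_{k-1},\qquad |y_i|\leq2\rho+2u_{k-1}+u_k\leq2\rho+2u_{k-2},$$
so $y\in W_{i,k-1}$. If $k+2\leq k_0$, then from $x\notin W_{i,k+1}$ we get either
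$$\beta_i(y)>2\rho-2w_{k+1}-w_k\geq2\rho-2w_{k+2}\quad\text{or}\quad |y_i|>2\rho+u_k\geq2\rho+2u_{k+1},$$
so $y\notin W_{i,k+2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $\varepsilon$ be the power of $2$ with $C_0/d\leq\varepsilon<2C_0/d$. For large $d$ we have $\varepsilon\leq\rho/8$. Apply Theorem \ref{realize} to the gauge of Lemma \ref{isgauge}, and let $\tau_d$ be the image of $K^+$. Through the resulting homeomorphism $\Sigma\to md\Delta$, a refinement of $m\tau_d$ corresponds to a rectilinear subdivision $K'$ of $K^+$. We work with $K'$, and identify $\Sigma$ with the positive orthant of $S^n$ by this homeomorphism followed by radial projection.

\smallskip
(1) \textit{Parallel copies of the link.} Write $w=w_{k_0}$ and $u=u_{k_0}$. Then $\rho/8<w\leq\rho/4$ and $u=\varepsilon^n/w^{n-1}$. Hence, for large $d$,
$$M:=\lfloor\rho/(4u)\rfloor\geq c\,d^n.$$
Put $A_{ij}=A_i+4ju\,e_i$ for $1\leq i\leq r$ and $1\leq j\leq M$. The set
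$$N_{ij}=\{x:\beta_i(x)\leq3w,\ |x_i-4ju|\leq3u\}$$
is contained in $W_{i,k_0}$, and hence in the interior of $Q$. It meets no $A_{i'j'}$ other than $A_{ij}$.

A simplex of $K'$ containing a point $x\in N_{ij}$ lies in a simplex of $K$. By \eqref{small}, its points differ from $x$ by at most $u$ in the $i$-th coordinate and by at most $w$ in the others. Using this three times we obtain the following.

\begin{quote}
$(*)$ If $\sigma_1,\sigma_2,\sigma_3\in K'$, where $\sigma_1$ meets $A_{ij}$, $\sigma_2$ meets $\sigma_1$ and $\sigma_3$ meets $\sigma_2$, then all three simplices lie in $N_{ij}$.
\end{quote}

(2) \textit{The signs.} Let $V_{ij}$ be the set of vertices of the closed simplices of $K'$ which meet $A_{ij}$. Give the sign $-1$ to the vertices in $\bigcup V_{ij}$ and the sign $+1$ to all the others. Let $f$ and $H$ be as in Section \ref{sprel}. Then $f<0$ on every $A_{ij}$.

Let $O_{ij}$ be the union of the open stars of the vertices in $V_{ij}$. By $(*)$, two different sets $V_{ij}$ are disjoint and are not joined by an edge. So the $O_{ij}$ are pairwise disjoint. Again by $(*)$, they lie in $U$. They cover the compact set $\Sigma\cap\{f\leq0\}$, and therefore each $O_{ij}\cap\{f\leq0\}$ is compact.

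It follows that $O_{ij}\cap\{f<0\}$ is open and closed in $S^n\setminus\widetilde H$. Thus the connected sets $A_{ij}$ lie in pairwise distinct components of $S^n\setminus\widetilde H$.

\smallskip
(3) \textit{The degree.} Let $P$ be a homogeneous polynomial of degree $D$, and let $\varphi$ be a homeomorphism of $\RP^n$ which carries $H$ onto the zero set of $P$. Lift it to a homeomorphism $\widetilde\varphi$ of $S^n$. After a rotation we may assume that the north pole is not in $\widetilde\varphi(U)$.

Let $\psi:U\to\R^n$ be $\widetilde\varphi$ followed by stereographic projection. This projection takes the zero set of $P$, minus the pole, onto that of $p(x)=P(2x,|x|^2-1)$, a polynomial of degree at most $2D$. By (2), the sets $\psi(A_{ij})$ lie in distinct components of $\{p\neq0\}$. Corollary \ref{count} gives $M\leq CD^2$, and hence $D\geq c\,d^{n/2}$.
\end{proof}

\begin{cor}
For every sufficiently large $d$ divisible by $4$ there is a primitive T-surface $H\subset\RP^3$ of degree $d$ with $\ad(H)\geq c\,d^{3/2}$.
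\end{cor}

\begin{proof}
Apply Theorem \ref{lower} to the refinement of $4\tau_{d/4}$ given by Remark \ref{obsfour}.
\end{proof}

Theorem \ref{lower} also has a purely combinatorial consequence: convexity cannot be restored by refining after a bounded dilation.

\begin{cor}
If $m\tau_d$ is refined by a convex lattice triangulation, then $m\geq c\,d^{n/2-1}$.
\end{cor}

\begin{proof}
By Theorem \ref{lower} and Fact \ref{viro}, $c\,d^{n/2}\leq md$.
\end{proof}

\begin{obs}
The complement of a T-hypersurface of degree $d$ has $O(d^n)$ components, since each of them contains a vertex. So the number $M$ above has the largest possible order of magnitude, and Corollary \ref{count} cannot give an exponent larger than $n/2$.
\end{obs}

\subsection{The upper bound}\label{supper}

\begin{teo}\label{upper}
Every T-hypersurface of degree $d\geq2$ in $\RP^n$ is ambient isotopic to a nonsingular real algebraic hypersurface of degree at most $C\,d^n\log^2d$.
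\end{teo}

We glue the linear pieces of $f$ with rational cut-off functions. The zero set of the result is then compared with $\widetilde H$ along a transverse flow, as in the smoothing of regular neighbourhoods. The cut-off is a variant of Newman's construction, and the details are in Appendix \ref{appnew}.

\begin{fact}[cf.~\cite{N}]\label{newman}
For $0<\delta\leq\frac12$ there is a rational function $\theta=p_1/p_2$, with $p_2>0$ on $\R$ and $\deg p_1,\deg p_2\leq C\log^2(1/\delta)$, such that\\
\emph{(i)} $0\leq\theta\leq1$ on $\R$, and $\theta\geq\frac12$ on $[0,\infty)$,\\
\emph{(ii)} $\theta\leq\delta^2$ and $|\theta'|\leq\delta^2$ on $[-1/\delta,-\delta]$, and\\
\emph{(iii)} $(|t|+\delta)\,|\theta'(t)|\leq C\delta^{-1/2}$ for all $t\in\R$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{upper}]
We use the notation of Section \ref{sprel}. Let $\delta=d^{-E}$, where $E$ is a large constant which will depend only on $n$. We write $O_*(z)$ for a quantity of absolute value at most $d^{C}z$, where $C$ does not depend on $E$.

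\smallskip
(1) \textit{A flow.} Put
$$\nu=\sum_v\lambda_v,\qquad X=\sum_vs(v)\lambda_v\,v,\qquad Y(x)=X(x)-\langle X(x),x\rangle x\quad(x\in S^n).$$
On $S^n$ we have $\nu(x)=\|x\|_1/d\geq1/d$. The flow $\phi_t$ of $Y$ sends $x$ to the normalization of $\sum_ve^{s(v)t}\lambda_v(x)v$. For $x\in\widetilde H$ we have $(f/\nu)(\phi_t(x))=\tanh t$. The map $(x,t)\mapsto\phi_t(x)$ is a homeomorphism from $\widetilde H\times\R$ onto $S^n\cap\{|f|<\nu\}$. In these coordinates the antipodal map is $(x,t)\mapsto(-x,(-1)^dt)$.

\smallskip
(2) \textit{A rational function.} Let $\sigma$ range over the $n$-simplices of $\widetilde\tau$. There are at most $2^{n+1}d^n$ of them. The vertices $v$ of $\sigma$ form a basis of $\R^{n+1}$. Let $\lambda_{\sigma,v}$ be the dual linear forms. Let $f_\sigma$, $\nu_\sigma$ and $X_\sigma$ be the linear maps which agree with $f$, $\nu$ and $X$ on the cone over $\sigma$.

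The vertices are integer vectors of length at most $d$. By Cramer's rule, all these linear maps have norm $O_*(1)$. Hence $f$, $\nu$ and $X$ are Lipschitz with constant $O_*(1)$. Moreover, $|\lambda_{\sigma,v}|\leq1/\delta$ on $S^n$ if $E$ is large. With $\theta$ as in Fact \ref{newman}, define
$$\chi_\sigma=\prod_{v\in\sigma}\theta(\lambda_{\sigma,v}),\qquad\Phi=\sum_\sigma\chi_\sigma f_\sigma.$$
Note that $\Phi(-x)=(-1)^d\Phi(x)$.

\smallskip
(3) \textit{Estimates.} Fix $x\in S^n$. All functions below are evaluated at $x$, and $Yg$ denotes the derivative of $g$ along $Y$. Call $\sigma$ \emph{near} if $\lambda_{\sigma,v}\geq-\delta$ for all its vertices $v$. If $\sigma$ is not near, then (ii) and (iii) give
$$\chi_\sigma\leq\delta^2,\qquad Y\chi_\sigma=O_*(\delta^{1/2}).$$

If $\sigma$ is near, then $x$ is at distance $O_*(\delta)$ from $\sum_v\max(\lambda_{\sigma,v},0)\,v$, which lies in the cone over $\sigma$. So $f-f_\sigma$, $\nu-\nu_\sigma$ and $X-X_\sigma$ are $O_*(\delta)$. Since $\lambda_{\sigma,v}\circ X_\sigma=s(v)\lambda_{\sigma,v}$, we obtain
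$$Y\lambda_{\sigma,v}=\big(s(v)-\langle X,x\rangle\big)\lambda_{\sigma,v}+O_*(\delta).$$
By (iii) it follows that $Y\chi_\sigma=O_*(\delta^{-1/2})$. Multiplying the last display by $s(v)$ and summing over $v$, we also get $Yf_\sigma=\nu+O_*(|f|+\delta)$.

Let $\chi$ be the sum of $\chi_\sigma$ over the near simplices. As $x$ lies in the cone over some simplex, (i) gives $\chi\geq2^{-n-1}$. Summing over $\sigma$,
\begin{equation}\label{est}
\Phi=\chi f+O_*(\delta),\qquad Y\Phi=\chi\nu+O_*\big(\delta^{1/2}+\delta^{-1/2}|f|\big).
\end{equation}
If $E$ is large, the first equality shows that $\Phi$ is nonzero and has the sign of $f$ wherever $|f|\geq\nu/2$. It also shows that $f=O_*(\delta)$ at every zero of $\Phi$. At such a point the second equality gives
$$Y\Phi\geq2^{-n-1}/d-O_*(\delta^{1/2})>0,$$
again for large $E$. We now fix $E$.

\smallskip
(4) \textit{The isotopy.} By (3), zero is a regular value of $\Phi|_{S^n}$, and all zeros lie in $\widetilde H\times(-1,1)$. On each line $\{x\}\times\R$ the function $\Phi$ changes sign and has positive derivative at every zero. So it has exactly one zero $t(x)$, which depends continuously on $x$ and satisfies $t(-x)=(-1)^dt(x)$. The maps
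$$(x,t)\mapsto\big(x,\ t+\mu\,t(x)\max(0,1-|t|/2)\big),\qquad0\leq\mu\leq1,$$
extended by the identity, form an isotopy of $S^n$. It commutes with the antipodal map and carries $\widetilde H$ onto $S^n\cap\{\Phi=0\}$.

\smallskip
(5) \textit{The degree.} The polynomial $\prod_{\sigma,v}p_2(\lambda_{\sigma,v})$ is even and positive. Multiplying $\Phi$ by it, we obtain a polynomial of degree at most $Cd^n\log^2d$ all of whose monomials have degree congruent to $d$ modulo $2$. We make it homogeneous by inserting powers of $|x|^2$, which does not change it on $S^n$. Since zero is a regular value, a small generic change of the coefficients gives a nonsingular hypersurface in the same isotopy class.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Appendix}

\subsection{Lattices and piecewise affine maps}\label{applat}

\begin{proof}[Proof of Fact \ref{frolov}]
Take a totally real number field of degree $n$, for instance a suitable subfield of a real cyclotomic field. Let $\Lambda\subset\R^n$ be the image of its ring of integers under the $n$ real embeddings. Every nonzero $x\in\Lambda$ satisfies $|x_1\cdots x_n|\geq1$, because this product is a norm.

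Let $T$ be a positive diagonal matrix of determinant one. The lattice $T\Lambda$ has the same property and the same covolume as $\Lambda$. So all its nonzero vectors have maximum norm at least $1$. By Minkowski's second theorem its last successive minimum is bounded independently of $T$. Hence there is $R$, independent of $T$, such that every closed cube of side $R$ meets $T\Lambda$. Any box of volume $R^n$ is mapped onto such a cube by some $T$, so we can take $V=R^n$.
\end{proof}

\begin{proof}[Proof of Fact \ref{orient}]
Extend $g$ by the identity to $\R^n$. The extension is a proper map of degree one with finite fibres. Its local degree at a point $x$ is the number of preimages near $x$ of any generic point near $g(x)$, because all Jacobians are positive. This number is at least one, since the image of a neighbourhood of $x$ contains open sets arbitrarily close to $g(x)$. The local degrees over a fibre add up to one, so $g$ is bijective. Hence it is a homeomorphism of $\R^n$, and it fixes the complement of $\Sigma$.
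\end{proof}

\subsection{A rational cut-off function}\label{appnew}

\begin{proof}[Proof of Fact \ref{newman}]
Let $a_k=2^{k-1}\delta$ for $0\leq k\leq N$, where $N$ is least with $a_N\geq1/\delta$. Thus $N\leq C\log(1/\delta)$. For an integer $m\geq1$ put
$$p(t)=\prod_{k=0}^N(a_k+t)^{2m},\qquad q(t)=\prod_{k=0}^N\frac{a_k-t}{a_k+t},\qquad\theta_0(t)=\frac{p(t)}{p(t)+p(-t)}.$$
The last denominator is positive on $\R$. We have $0\leq\theta_0\leq1$ and $\theta_0(-t)=1-\theta_0(t)$.

Let $t\geq0$. Then $\theta_0=1/(1+q^{2m})$, and every factor of $q$ has absolute value at most $1$. So $\theta_0(t)\geq\frac12$ and $|q'(t)|\leq2(N+1)/(a_0+t)$. Therefore
$$\theta_0(-t)\leq q(t)^{2m},\qquad|\theta_0'(\pm t)|\leq\frac{4m(N+1)\,|q(t)|^{2m-1}}{a_0+t}.$$
If $a_k\leq t\leq a_{k+1}$, the $k$-th factor of $q$ has absolute value at most $\frac13$. Hence $|q|\leq\frac13$ on $[a_0,a_N]$. We can thus choose $m\leq C\log(1/\delta)$ so that $\theta_0$ and $|\theta_0'|$ are at most $\delta^2$ on $[-a_N,-a_0]$.

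The function $\theta(t)=\theta_0(t+a_0)$ has the required degree and satisfies (i) and (ii). Finally, since $|t|+\delta\leq3(a_0+|t+a_0|)$, we have
$$(|t|+\delta)|\theta'(t)|\leq12m(N+1)\leq C\delta^{-1/2}.\qedhere$$
\end{proof}

\end{document}
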